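\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\at}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\fail}{fail}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

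\title{A Continuous Sparse Fourier Transform with\\ Optimal Duration and Sample Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine for how long, and at how many points, a noisy signal must be sampled to recover a sparse continuous spectrum. Let $x=x^*+g$ on $[0,T]$, where $x^*$ is a sum of $k$ tones with $\eta$-separated frequencies in $[-F,F]$ and $g$ is arbitrary noise. Price and Song recovered the tones, with error proportional to the noise and probability $1-1/\poly(k)$, from $O(k\log(FT)\log(k/\delta)\log k)$ samples over a duration of order $\log(k/\delta)/\eta$. Here $1/\delta$ is the largest signal-to-noise ratio that is exploited.

We obtain the same guarantees for every $T\ge(2+\eps)/\eta$ from $O(k\log(FT))$ nonadaptive samples, in time $k^{1+\gamma}\polylog(FT/\delta)$, for any constants $\eps,\gamma>0$. Neither the duration nor the samples depend on $\delta$. Both are optimal: the constant $2$ cannot be lowered, and $\Omega(k\log(FT))$ samples are necessary even for adaptive algorithms. With $O(k\log k\log\log k)$ further samples, the running time drops to $k\polylog(FT/\delta)$.
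\end{abstract}

\section{Introduction}

A signal whose energy lies in $k$ frequencies can be transformed in time nearly linear in $k$, without reading most of it. For the discrete Fourier transform of length $n$ the cost in samples is well understood: $O(k\log n)$ samples suffice~\cite{IK14,K17}, and $\Omega(k\log(n/k))$ nonadaptive ones are needed~\cite{DIPW}.

Physical signals have frequencies that lie on no grid, and there less is known. The observation time becomes a second resource, since nearby frequencies look alike over a short interval. The robust sublinear-time algorithms for this setting, starting with that of Price and Song~\cite{PS15}, lose logarithmic factors in both resources, and the losses grow with the signal-to-noise ratio. This paper removes them.

We use the model of~\cite{PS15}. Write $e(t)=\exp(2\pi\mathbf{i}t)$. We may sample, at any $t\in[0,T]$, a signal
\[
x(t)=x^*(t)+g(t),\qquad x^*(t)=\sum_{i=1}^k v_i\,e(f_it).
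\]
The pairs $(v_i,f_i)$ are the \emph{tones}. The frequencies lie in $[-F,F]$ and satisfy $|f_i-f_j|\ge\eta$ for $i\ne j$. The noise $g$ is any square-integrable function, fixed before the algorithm makes its random choices. We assume $FT\ge2$. For a parameter $\delta>0$, the noise level is
\[
\N^2=\frac1T\int_0^T|g(t)|^2\dd t+\delta\sum_{i=1}^k|v_i|^2 .
\]

\paragraph{Thought experiment: a quiet tone beside a loud one.}
Suppose two tones are $\eta$ apart and one is a million times louder than the other. A filter that passes the quiet tone and blocks the loud one has to be long, and its length grows with the logarithm of the ratio. This is the source of the factor $\log(k/\delta)$ in~\cite{PS15}. But one could instead estimate the loud tone roughly, subtract it, and repeat. Each repetition only has to gain a factor of two, so a crude filter should be enough. If the repetitions can also share their samples, then the ratio should affect nothing except the running time. Our first theorem confirms this for $k$ tones, down to the shortest possible duration.

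\begin{theorem}[Tone estimation]\label{thm:tone}
Fix $\eps\in(0,1]$ and suppose that $T\ge(2+\eps)/\eta$. Let $\delta,\gamma\in(0,1/2]$ and $p\in(0,1/10]$. There is an algorithm that takes
\[
O\Big(k\log\frac{FT}{p}+k\log\frac kp\,\log\frac1\gamma\Big)
\]
nonadaptive samples, runs in time $k\,(k/p)^{\gamma}\polylog(FT/(p\delta))$, and returns $k$ tones $(v_i',f_i')$. With probability at least $1-p$ they can be indexed so that
\begin{equation}\label{eq:1}
|v_i'-v_i|\lesssim\N\quad\text{and}\quad|f_i'-f_i|\lesssim\frac{\N}{T|v_i|}\qquad\text{whenever }|v_i|\ge C\N,
\end{equation}
and moreover
\begin{equation}\label{eq:2}
\sum_{i=1}^k\frac1T\int_0^T\big|v_i'e(f_i't)-v_ie(f_it)\big|^2\dd t\lesssim\N^2 .
\end{equation}
The constant $C$ and all implied constants depend only on $\eps$.
\end{theorem}

No additional duration is needed to reconstruct the signal.

\begin{theorem}[Signal estimation]\label{thm:signal}
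On the same event, $x'(t)=\sum_i v_i'e(f_i't)$ satisfies
\begin{equation}\label{eq:3}
\frac1T\int_0^T|x'(t)-x(t)|^2\dd t\lesssim\N^2 .
\end{equation}
\end{theorem}

The following table takes $p=1/\poly(k)$, as in~\cite{PS15}. Its second line has $\gamma$ constant and its third has $\gamma\approx1/\log k$.
\begin{center}\small
\begin{tabular}{llll}
\hline
 & Duration & Samples, $O(\cdot)$ & Time\\\hline
\cite{PS15} & $O(\log(k/\delta)/\eta)$ & $k\log(FT)\log(k/\delta)\log k$ & $O(k\log(FT)\log(FT/\delta)\log k)$\\
Here & $(2+\eps)/\eta$ & $k\log(FT)$ & $k^{1+\gamma}\polylog(FT/\delta)$\\
Here & $(2+\eps)/\eta$ & $k\log(FT)+k\log k\log\log k$ & $k\polylog(FT/\delta)$\\\hline
\end{tabular}
\end{center}

The sample complexity and the duration are both the best possible.

\begin{theorem}[Lower bound on samples]\label{thm:lbsamples}
For every $A\ge1$ there are $c,\delta_0>0$ with the following property. Let $1/T\le\eta\le F/(8k)$, $\delta\le\delta_0$ and $p\le1/10$. Suppose an algorithm, possibly adaptive, takes at most $m$ samples and on every input satisfies~\eqref{eq:2} with right side $A^2\N^2$, with probability $1-p$. Then
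\[
m\ge c\,\big(k\log(FT/k)+k\log(1/p)\big).
\]
The same holds with~\eqref{eq:3} in place of~\eqref{eq:2}.
\end{theorem}

For $p=1/\poly(k)$ the bound is $\Omega(k\log(FT))$, with no restriction on how close $k$ is to $FT$ beyond $F\ge 8k\eta$.

\begin{theorem}[Lower bound on duration]\label{thm:lbduration}
Let $\eps\in(0,1]$, $T=(2-\eps)/\eta$ and $FT\ge2k$. Suppose an algorithm that sees all of $x$ on $[0,T]$ satisfies~\eqref{eq:2} with right side $A^2\N^2$, with probability above $1/2$ on every input. Then $A\ge c\min\{\delta^{-1/2},\,k^{-1/2}\exp(c\eps^2k)\}$ for an absolute constant $c>0$.
\end{theorem}

\paragraph{Error guarantees.}
The bounds~\eqref{eq:1}--\eqref{eq:3} are exactly those of~\cite{PS15}, where the frequency precision in~\eqref{eq:1} is shown to be optimal. In our algorithm $\delta$ only sets the number of iterations, so a fixed set of samples supports any desired precision. The algorithm is given $k,F,T$ and $\eps$. It needs no estimate of the noise or of the amplitudes.

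\paragraph{Other factors.}
Running times count real arithmetic operations, comparisons, rounding and evaluations of $e(\cdot)$. The samples lie on arithmetic progressions that wrap around modulo $T$.

Some things remain open. Our nearly linear time algorithm is sample-optimal when $\log k\log\log k=O(\log FT)$. For larger $k$ we obtain either the optimal sample count or nearly linear time, and we do not know how to obtain both at once. The power of the logarithm in our running time is higher than in~\cite{PS15}, and our constants are far from practical. Finally, for constant $p$ and $k=(FT)^{1-o(1)}$, a gap remains between $k\log(FT/k)$ and $k\log(FT)$.

\subsection{Comparison to Naive Methods}

\paragraph{Windowing and a discrete transform.}
After multiplication by a window that gives accuracy $\delta$, each tone occupies a number of Fourier coefficients that grows with $1/\delta$. A discrete sparse transform pays for all of them. With a fixed window, one can instead subtract and repeat on fresh samples, but this multiplies the sample count by the number of repetitions, about $\log(1/\delta)$.

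\paragraph{Independent repetition.}
A sublinear-time transform with constant success probability can be amplified by running it $\log k$ times. That costs $k\log(FT)\log k$ samples, which is the product of the two terms whose sum appears in Theorem~\ref{thm:lbsamples}.

\subsection{Previous Work in Similar Settings}

The closest work is~\cite{PS15}, which strengthened the noise tolerance of~\cite{BCGLS}. It needs duration $O((\log(1/\delta)+\log^2k)/\eta)$ for~\eqref{eq:3}. Jin, Liu and Song~\cite{JLS} extended the result to constant dimension and reduced that duration to $O(\log(k/\delta)/\eta)$ in dimension one. A variant of the Price--Song algorithm is used in~\cite{KKLZ} to learn mixtures. We know of no earlier sublinear-time algorithm that achieves~\eqref{eq:2} with a duration independent of $k$ and $\delta$.

Moitra~\cite{M15} identified the threshold $2/\eta$ for samples on the Nyquist grid. His algorithm reads the whole grid and amplifies the noise by a polynomial factor. Sharper error bounds for such subspace methods appear in~\cite{FLL}. Price and Song asked whether Moitra's lower bound survives when samples may be taken anywhere. Theorem~\ref{thm:lbduration} says that it does, and its proof is an adaptation of his construction.

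Without a frequency gap the tones cannot be recovered, but the signal can~\cite{CKPS,SSWZ}. Recently Cai, Chen, Shao and Wang~\cite{CCSW} did this with $\wt O(k)$ samples and time at constant relative accuracy, with an output that is not a sum of $k$ tones.

In the discrete setting, Indyk and Kapralov~\cite{IK14} use $O(k\log n)$ samples and $\wt O(n)$ time. Kapralov~\cite{K17} reaches time $k\polylog n$ with success probability $4/5$. Both assume a polynomial signal-to-noise ratio and an estimate of the noise. Cheraghchi and Lyu~\cite{CL26} remove these assumptions, in every dimension, using $O(k\log n\log k)$ samples and $\poly(k\log n)$ time. For adaptive sampling, \cite{HIKP} proves a lower bound of $\Omega(k\log(n/k)/\log\log n)$. Theorem~\ref{thm:lbsamples} has no such $\log\log$ loss.

\section{Algorithm Overview}

The algorithm maintains an estimate of the spectrum and halves its error $\nu$ in each stage, in the manner of model-based iterative recovery~\cite{BCDH}. A stage finds the large Fourier coefficients of the windowed residual, to within a small multiple of $\nu$, and then corrects the estimate.

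\paragraph{Local correction.}
Rescale so that $T=1$. Two spectra with gaps above $2$ together have density below $1$. An Ingham-type argument~\cite{I36,BKL} then shows that their difference near a frequency $s$ is controlled by the Fourier coefficients near $s$. We can therefore correct the estimate near $s$ by solving a fitting problem of constant size. Each correction is limited to size $2\nu$. Once the noise near $s$ exceeds $\nu$, the remaining corrections there form a geometric series and do no harm. For this reason the noise level need not be known.

\paragraph{Reusing the samples.}
The residual depends on the samples, so we cannot treat it as a fixed signal. We show instead that in every stage it is bounded, coefficient by coefficient, by $\nu\rho$ plus the noise, where $\rho$ is a fixed vector with $\|\rho\|_1=O(k)$. A hashing that is good for $\rho$ is then good in all stages. The idea of dominating the residuals by fixed vectors comes from~\cite{IK14,K17}.

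\paragraph{Location with high probability.}
As in~\cite{HIKP,PS15}, we hash a frequency $n$ to $\sigma n\bmod1$ and read information about $n$ from phase differences. To find every large coefficient we need about $\log k$ hashings. We can afford only a constant number of phases per hashing on average, so the information from different hashings has to be joined. For general linear sketches this is done in~\cite{LNNT}, using measurements that are not available here.

We use related hashings. If $\sigma'=\sigma+j/q$, then $\sigma n$ and $n\bmod q$ determine $\sigma'n$. For a random prime $q$, the hashings $\sigma+j/q$ behave like fresh ones, except with probability about $1/q$. We arrange the hashings in a binary tree. At a leaf, $q$ is small and we try every residue. Each node uses its residue to decode the residue modulo its parent's prime, which has twice as many bits. A parent needs only one successful child, so the failure probability is roughly squared at each level. Every level below the root costs $O(k\log(k/p))$ samples, and there are $O(\log(1/\gamma))$ levels.

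\section{Proof Outline}\label{sec:outline}

This section states the main lemmas. They are proved in the appendices.

\paragraph{Notation.}
We rescale so that $T=1$, and call a set of frequencies \emph{separated} if its gaps are at least $2+\eps$. Note that $k\le F+1$. Constants in $\lesssim$, $\eqsim$ and $O(\cdot)$ may depend on $\eps$. For functions, $\|\cdot\|_2$ is the norm of $L^2[0,1]$, and $\T=\R/\Z$.

The \emph{atom} $v\at f$ is the measure with mass $v\in\C$ at $f$. The true spectrum is $\mu^*=\sum_iv_i\at{f_i}$. For a finitely supported measure $\mu$, define
\[
x_\mu(t)=\int e(ft)\dd\mu(f),\qquad
\|\mu\|=\sup\Big\{\Big|\int\varphi\dd\mu\Big| : |\varphi|\le1,\ \varphi\text{ is $1$-Lipschitz}\Big\}.
\]
Our window is $w(t)=\sin^2(\pi t)$ on $[0,1]$. With $\wh w(u)=\int_0^1w(t)e(-ut)\dd t$, the Fourier coefficients of $wx_\mu$ are
\[
\Phi\mu(n)=\int\wh w(n-f)\dd\mu(f),\qquad n\in\Z .
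\]
Let $W(u)=(1+|u|)^{-3}$. For $s\in\Z$ let $\chi_s(f)=\max(0,1-|f-s|)$. These functions sum to $1$. If $\lambda$ has separated support, then $\chi_s\lambda$ is a single atom, possibly zero.

A \emph{state} $\alpha$ assigns to each $s\in\Z$ an atom $\alpha_s$ located in $[s-1,s+1]$, with $\alpha_s=0$ for $|s|>\lceil F\rceil$. We put
\[
\alpha_s^*=\chi_s\mu^*,\qquad \err(s)=\|\alpha_s-\alpha_s^*\|,\qquad \mu_\alpha=\sum_s\alpha_s,\qquad h_\alpha=\Phi(\mu^*-\mu_\alpha).
\]

\paragraph{Key Lemmas.}
First we relate the norm $\|\cdot\|$ to the quantities in the theorems.

\begin{lemma}\label{lem:dist}
For atoms $\tau=v\at f$ and $\tau'=v'\at{f'}$, with $d=\min(1,|f-f'|)$,
\[
\max(|v-v'|,\,|v|d)\le\|\tau-\tau'\|\le|v-v'|+2|v|d\qquad\text{and}\qquad\|\tau-\tau'\|\eqsim\|x_\tau-x_{\tau'}\|_2 .
\]
If $\mu$ is supported in $[s-1,s+1]$, then $|\Phi\mu(n)|\lesssim W(n-s)\|\mu\|$.
\end{lemma}

The last inequality has a converse for separated measures. This is where the constant $2$ enters.

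\begin{lemma}[Local stability]\label{lem:stable}
There is $C_0=C_0(\eps)\ge1$ such that, for all $\lambda,\lambda'$ with finite separated supports and all $s\in\Z$,
\[
\|\chi_s\lambda-\chi_s\lambda'\|\le C_0\sum_{n\in\Z}W(n-s)\,|\Phi(\lambda-\lambda')(n)| .
\]
\end{lemma}

Location rests on the next two lemmas. The first says that related hashings are nearly as good as independent ones. The small shift $\xi$ is needed because the noise may contain arbitrarily high frequencies.

\begin{lemma}[Mixing]\label{lem:mix}
Let $0<\zeta\le1/2$ and let $\ell\ge1$ be an integer. Let $q$ be a uniformly random prime in $[2^\ell,2^{\ell+1}]$. For measurable $\phi:\T\to[0,1]$, define $P_q\phi(\sigma)=\E\,\phi(\sigma+j/q+\xi)$, with $j$ uniform in $\Z_q$ and $\xi$ uniform in $[0,\zeta]$. Then $P_q\phi$ has the same mean as $\phi$, and
\[
\E_q\Var_\sigma\big(P_q\phi(\sigma)\big)\lesssim2^{-\ell}\log(1/\zeta).
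\]
\end{lemma}

\begin{lemma}[Decoding a residue]\label{lem:code}
For integers $q\ge2$ and $L\ge\log_2q$ there is a multiset $\cB\subset\frac1q\Z$ with $L\le|\cB|\lesssim L$, constructible in expected time $\poly(L)$, that has the following decoder. Given unit complex numbers $(\omega_\beta)_{\beta\in\cB}$, the decoder lists at most $101$ residues in time $\poly(L)$. The list contains every $r\in\Z_q$ such that $|\omega_\beta-e(\beta r)|\le1/20$ for all but a $10^{-3}$ fraction of the $\beta$.
\end{lemma}

Together they give a sparse transform that succeeds on a whole family of inputs at once.

\begin{lemma}[Large coefficients]\label{lem:heavy}
Fix $\kappa\in(0,1)$. Given $N,K\ge2$ and $p,\gamma\in(0,1/2]$, one can draw
$O(K\log(NK/p)+K\log(K/p)\log(1/\gamma))$ points of $\T$ with the following property. Fix $\rho:\Z\to[0,\infty)$, $G\in L^2(\T)$ and $\nu_*>0$ with $\|\rho\|_1\le K$ and $\|G\|_2^2\le K\nu_*^2$. With probability $1-p$, the following holds simultaneously for all $\nu\ge\nu_*$ and all $h$ with $|h|\le\nu\rho$ pointwise.

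Given $\nu$ and the values of $Y(t)=\sum_nh(n)e(nt)+G(t)$ at the points, each to within $\kappa\nu/1000$, the procedure $\mathsf{Heavy}$ returns a vector $z$ with $O(K)$ nonzero entries and
\[
|z(n)-h(n)-\wh G(n)|\le\kappa\nu\qquad\text{for all }|n|\le N .
\]
On any input it runs in time $K(K/p)^\gamma\polylog(NK/p)$. Constants depend on $\kappa$.
\end{lemma}

Next we turn these coefficients into a better state.

\begin{lemma}[Local correction]\label{lem:fit}
There are constants $\kappa\in(0,1)$, $M\in\mathbb N$ and a procedure $\mathsf{LocalFit}(s,\nu,\alpha,z)$ that returns an atom $\wt\alpha_s$ in $[s-1,s+1]$ with $\|\wt\alpha_s-\alpha_s\|\le2\nu$. It reads $\alpha$ and $z$ only within distance $M$ of $s$, returns $0$ if they vanish there, and takes time $O(\log(2+\|\alpha_s\|/\nu))$. Suppose that
\begin{enumerate}
\item[(i)] $\err(s')\le\nu$ for $|s'-s|\le M$, and $\err(s')\le5\nu(1+|s'-s|/M)$ for all $s'$;
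\item[(ii)] $|z(n)-h_\alpha(n)|\le3\kappa\nu$ for $|n-s|\le M$.
\end{enumerate}
Then $\|\wt\alpha_s-\alpha_s^*\|\le\nu/2$, and $\wt\alpha_s=0$ if $\alpha_s^*=0$.
\end{lemma}

Alternating the two procedures brings the total error down to the noise level.

\begin{lemma}\label{lem:stages}
Suppose that $v=0$ or $\|g\|_2\le\|v\|_2/5$. Within the sample and time bounds of Theorem~\ref{thm:tone}, and with probability $1-O(p)$, Algorithm~\ref{alg:main} computes a state with $O(k)$ nonzero atoms and $\sum_s\err(s)^2\lesssim\N^2$.
\end{lemma}

It remains to read off $k$ tones and to pass from~\eqref{eq:2} to~\eqref{eq:3}.

\begin{lemma}\label{lem:extract}
From a state with $O(k)$ nonzero atoms, $\mathsf{Extract}$ computes $k$ tones in time $O(k\log(2k))$. The nonzero ones have frequency gaps at least $1$, and for a suitable indexing $\sum_i\|v_i'\at{f_i'}-v_i\at{f_i}\|^2\lesssim\sum_s\err(s)^2$.
\end{lemma}

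\begin{lemma}\label{lem:convert}
If the nonzero tones $(v_i',f_i')$ have frequency gaps at least $1$, then
$\|x'-x^*\|_2^2\lesssim\sum_i\|v_i'\at{f_i'}-v_i\at{f_i}\|^2$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:tone} and~\ref{thm:signal}]
Run the algorithm with $p$ divided by a large constant. If $\|g\|_2\le\|v\|_2/5$, then Lemmas~\ref{lem:stages}, \ref{lem:extract} and~\ref{lem:dist} give~\eqref{eq:2}. Otherwise, apply the same lemmas to the decomposition with signal $0$ and noise $x$. By Fact~\ref{fact:mv}, $\|x\|_2\lesssim\|g\|_2$, so we get $\|v'\|_2\lesssim\N$. Since also $\|v\|_2\le5\N$, \eqref{eq:2} holds again. Now Lemma~\ref{lem:dist} gives~\eqref{eq:1} and Lemma~\ref{lem:convert} gives~\eqref{eq:3}.
\end{proof}

\appendix

\section{Notation and Definitions: Tools and Hashing}\label{sec:tools}

Besides the prime number theorem and standard tail bounds, we use three known results.

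\begin{fact}[\cite{MV}]\label{fact:mv}
If finitely many reals $f_j$ have gaps at least $d$, and $I$ is an interval, then
\[
(|I|-1/d)\sum_j|c_j|^2\le\int_I\Big|\sum_jc_je(f_jt)\Big|^2\dd t\le(|I|+1/d)\sum_j|c_j|^2 .
\]
\end{fact}

\begin{fact}[Tarski--Seidenberg, see \cite{BPR}]\label{fact:ts}
A fixed first-order formula over the reals is equivalent to a fixed quantifier-free one. Its truth at given values of the free variables can therefore be decided with $O(1)$ arithmetic operations and comparisons.
\end{fact}

\begin{fact}[\cite{DR}]\label{fact:nufft}
Given $O(B)$ pairs $(c_s,\theta_s)\in\C\times\T$, the sums $\sum_sc_se(j\theta_s)$ for all $|j|<B$ can be computed to within $\xi\sum_s|c_s|$ in time $B\polylog(B/\xi)$.
\end{fact}

\begin{definition}[Measurement]\label{def:meas}
Let $B$ be a power of two and $c_j=(B-|j|)/B^2$. For $\sigma,a\in\T$, the measurement $(\sigma,a)$ of a function $Y$ on $\T$ is
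\[
U_{\sigma,a}(\theta)=\sum_{|j|<B}c_j\,Y(a+j\sigma)\,e(-j\theta).
\]
It uses $2B-1$ samples. One FFT evaluates it on the \emph{grid} $\frac1{16B}\Z/\Z$.
\end{definition}

The associated filter is the Fej\'er kernel
$\Gamma(\theta)=\sum_jc_je(j\theta)=\big(\frac{\sin\pi B\theta}{B\sin\pi\theta}\big)^2$.
It satisfies $\Gamma(u)\ge1/2$ for $|u|\le1/(4B)$, and $\Gamma(\theta)\le\min(1,(2B\theta)^{-2})$ for $|\theta|\le1/2$. Also $\sum_j c_j=1$, $\sum_j c_j^2\le1/B$ and $\sum_j j^2c_j^2\le B$.

We will use freely that multiplying a measure by a bounded Lipschitz function $\psi$ increases $\|\cdot\|$ by a factor of at most $\|\psi\|_\infty+\mathrm{Lip}(\psi)$. We also use $\sum_nW(n)<2$ and $\sum_nW(n-s)W(n-s')\lesssim W(s-s')$.

\section{Proofs of basic lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:dist}]
The lower bound follows from the test functions $1$ and $\min(1,|\cdot-f'|)$. For the upper bound, write $v\varphi(f)-v'\varphi(f')=(v-v')\varphi(f')+v(\varphi(f)-\varphi(f'))$. By \cite[Lemma~3.1]{PS15}, $\|x_\tau-x_{\tau'}\|_2\eqsim|v-v'|+|v|d$, which gives the equivalence.

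The functions $w(t)$ and $tw(t)$ vanish to second order at $0$ and $1$. Three integrations by parts give $|\wh w(u)|+|\wh w{}'(u)|\lesssim W(u)$. The last claim follows by testing $\mu$ against $\wh w(n-\cdot)$ on $[s-1,s+1]$, extended by constants.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Put $\eta_0=2+\eps$. Fix $l$ with $1/\eta_0<l<1/2$, and let $c=(1-2l)/4$. Write $\check\varphi(f)=\int\varphi(t)e(ft)\dd t$. Let $\Lambda$ be finite and separated, and let $a\in\Lambda$. By Fact~\ref{fact:mv}, in $L^2[-l/2,l/2]$ the function $e(at)$ has distance $\gtrsim1$ from the span of the other exponentials. Hence there is a function $\varphi_{\Lambda,a}$ on $[-l/2,l/2]$, of $L^2$ norm $\lesssim1$, whose transform is $1$ at $a$ and $0$ on $\Lambda\setminus\{a\}$.

Let $\Lambda,\Lambda'$ be the supports of $\lambda,\lambda'$. Put $D=\lambda-\lambda'$ and $Q=\sum_nW(n-s)|\Phi D(n)|$. Let $\tau=v\at a$ be an atom of $\lambda$ with $|a-s|<1$. We claim that
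\begin{equation}\label{eq:partner}
\|\tau-\tau'\|\lesssim Q,\quad\text{where $\tau'$ is either zero or an atom of $\lambda'$.}
\end{equation}
At most one atom of $\lambda'$ lies at distance less than $1$ from $a$. Call it $v'\at b$, and set $b=a$, $v'=0$ if there is none. Let $\Lambda_1=\{f\in\Lambda':1\le|f-a|<\eta_0\}$, which has at most two points. Let $\Lambda_2=\{a\}\cup\{f\in\Lambda':|f-a|\ge\eta_0\}$, which is separated. Fix a smooth $\varphi_0$ supported in $[-c,c]$ with integral $1$, and define
\[
\Psi(f)=e\Big(\frac{f-a}2\Big)\,\check\varphi_{\Lambda,a}(f)\,\check\varphi_{\Lambda_2,a}(f)\,\check\varphi_0(f-a)\prod_{f_1\in\Lambda_1}\frac{f-f_1}{a-f_1}.
\]
Then $\Psi(a)=1$, and $\Psi$ vanishes on $(\Lambda\cup\Lambda')\setminus\{a,b\}$.

Both $\Psi(f)$ and $(f-b)\Psi(f)$ have the form $\check\psi(f)$, with $\psi$ supported in $[\frac12-l-c,\frac12+l+c]=[c,1-c]$. They decay faster than any power of $|f-a|$, with constants depending only on $\eps$. So each derivative of $\psi(t)e(at)$ is $O(1)$. Since $w$ is smooth and bounded below on $[c,1-c]$, we get $|\int_0^1(\psi/w)(t)e(nt)\dd t|\lesssim W(n-a)\lesssim W(n-s)$. By Parseval's identity,
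\[
\Big|\int\check\psi\dd D\Big|=\Big|\int_0^1\frac\psi w\cdot wx_D\dd t\Big|\lesssim Q .
\]
The two choices of $\check\psi$ give $|v-v'\Psi(b)|\lesssim Q$ and $|v||a-b|\lesssim Q$.

The function $\Psi$ is $C$-Lipschitz for some $C=O(1)$. If $|a-b|>1/(2C)$, then $|v|\lesssim Q$ and we take $\tau'=0$. Otherwise $|\Psi(b)|\ge1/2$ and
\[
|(v-v')\Psi(b)|\le|v-v'\Psi(b)|+C|v||a-b|\lesssim Q,
\]
so $\tau'=v'\at b$ works. This proves~\eqref{eq:partner}.

By symmetry, assume $\|\chi_s\lambda\|\ge\|\chi_s\lambda'\|$ and $\chi_s\lambda=\chi_s\tau\ne0$. By~\eqref{eq:partner}, $\|\chi_s\tau-\chi_s\tau'\|\lesssim Q$. If $\chi_s\tau'\ne0$, it equals $\chi_s\lambda'$ and we are done. Otherwise $\|\chi_s\lambda'\|\le\|\chi_s\lambda\|\lesssim Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
The operator $P_q$ multiplies the $m$-th Fourier coefficient by $\mathbf 1[q\mid m]\cdot\E e(m\xi)$. In particular it preserves the mean. For $m\ne0$ we have $|\E e(m\xi)|\le\min(1,1/(|m|\zeta))$. There are $\gtrsim2^\ell/\ell$ primes in the range, and at most $(\log_2|m|)/\ell$ of them divide $m$. Therefore
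\[
\E_q\Var(P_q\phi)\lesssim\sum_{m\ne0}|\wh\phi(m)|^2\,2^{-\ell}\log|m|\cdot\min\big(1,(m\zeta)^{-2}\big)\lesssim2^{-\ell}\log(1/\zeta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
We concatenate a Chinese remainder code~\cite{GRS} with small-bias sets~\cite{AR}, and round the result to $\frac1q\Z$.

Choose $P=\Theta(L)$ so that the product $\Pi$ of the $J=O(P/\log P)$ primes in $[P,2P]$ is at least $2^{4L}\ge q^4$. For each such prime $b$, choose a multiset $A_b\subset\Z_b$ with
\[
\Big|\E_{a\in A_b}e(ay/b)\Big|\le1/2\qquad\text{for all }y\not\equiv0\pmod b .
\]
We take all $A_b$ of the same size $\Theta(\log P)$, at least $\log_2(2P)$. By Hoeffding's inequality a random multiset works with probability at least $1/2$, and this can be checked in time $\poly(P)$. For each $b$ and $a\in A_b$, put into $\cB$ the multiple of $1/q$ nearest to $a/b$. Thus $\beta=a/b+t_\beta/q$ with $|t_\beta|\le1/2$.

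Let $r\in[0,q)$ be an integer as in the statement. Then $e(\beta r)=e(ar/b)\,e(t_\beta r/q)$. The decoder tries each $\varrho\in\{0,0.01,\dots,1\}$ and outputs at most one residue for each. Consider a $\varrho$ with $|\varrho-r/q|\le1/200$. The numbers $\omega_\beta'=\omega_\beta e(-t_\beta\varrho)$ are within $0.1$ of $e(ar/b)$, apart from a $10^{-3}$ fraction of exceptions.

For all but $J/50$ of the primes $b$, at most a $1/20$ fraction of the entries belonging to $b$ are exceptional. For such a prime, $\E_a|\omega_\beta'-e(ar/b)|\le0.2$. So $|\E_a\omega'_\beta e(-ay/b)|$ is at least $0.8$ for $y\equiv r$ and at most $0.7$ for all other $y$. The decoder takes a maximizing $y$ for each $b$, and combines these into $X\in[0,\Pi)$ by Chinese remaindering.

The product $E$ of the primes at which $X\not\equiv r$ is at most $(2P)^{J/50}\le\Pi^{1/25}$. We have $X-r=j\Pi/E$ for an integer $j$, so $|X/\Pi-j/E|<q/\Pi$. Distinct fractions with denominators at most $\Pi^{1/25}$ differ by at least $\Pi^{-2/25}>2q/\Pi$. Hence $j/E$ is the unique such fraction closest to $X/\Pi$. The continued fraction algorithm finds it, and $r=X-\Pi j/E$.
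\end{proof}

\section{Proofs for one stage of recovery}

\subsection*{Finding the large coefficients: proof of Lemma~\ref{lem:heavy}}

Write $y=h+\wh G$. Every $n$ with $|y(n)|\ge\kappa\nu/2$ lies in the fixed set
\[
S=\{n:\rho(n)+|\wh G(n)|/\nu_*\ge\kappa/2\},\qquad |S|\le20K/\kappa^2 .
\]

\paragraph{Good measurements.}
Fix $n$. Let $Z_j=G(a+j\sigma)e(-n(a+j\sigma))-\wh G(n)$ and $V(u)=\sum_jc_jZ_je(-ju)$. Expanding Definition~\ref{def:meas} gives
\[
U_{\sigma,a}(\sigma n+u)=y(n)e(na)\Gamma(u)+\sum_{m\ne n}h(m)e(ma)\Gamma(\sigma(m-n)-u)+e(na)V(u).
\]
With suprema over $|u|\le1/(4B)$, define
\[
I_n(\sigma,a)=\sum_{m\ne n}\rho(m)\sup_u\Gamma(\sigma(m-n)-u)+\nu_*^{-1}\sup_u|V(u)| .
\]
Call $(\sigma,a)$ \emph{good for $n$} if $I_n\le\kappa/1000$, and \emph{bad} otherwise. This notion does not involve $h$ or $\nu$. For a good measurement, the value computed from the approximate samples satisfies
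\begin{equation}\label{eq:good}
\big|U_{\sigma,a}(\sigma n+u)-y(n)e(na)\Gamma(u)\big|\le\kappa\nu/500\qquad\text{for all }|u|\le1/(4B).
\end{equation}

Let $(\sigma,a)$ be uniform on $\T^2$. For $m\ne n$ the point $\sigma(m-n)$ is uniform, so the sum in $I_n$ has mean $O(K/B)$. The points $a+j\sigma$ are pairwise independent and uniform. So the $Z_j$ are uncorrelated, with mean zero and variance at most $\|G\|_2^2$. This gives $\E|V(0)|\le\|G\|_2/\sqrt B$ and $\E|V'(u)|\le2\pi\sqrt B\|G\|_2$. Since $\sup|V|\le|V(0)|+\int_{|u|\le 1/(4B)}|V'|$, we conclude that
\[
\E I_n\lesssim K/B+\sqrt{K/B}.
\]
Choose $B=\Theta(K)$ so that a uniform measurement is bad for $n$ with probability at most $10^{-5}$.

\paragraph{Estimation.}
Draw $O(\log(N/p))$ independent uniform measurements. With probability $1-p/2$, for every $|n|\le N$ a majority of them are good for $n$. To estimate $y(n)$, compute $U_{\sigma,a}(\theta)e(-na)/\Gamma(\theta-\sigma n)$ for each measurement, where $\theta$ is the grid point nearest to $\sigma n$. Then take the medians of the real and imaginary parts. By~\eqref{eq:good} the error is at most $\kappa\nu/4$.

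Below we compute a list of candidates in $[-N,N]$ that contains every $|n|\le N$ with $|y(n)|\ge\kappa\nu$. The vector $z$ consists of those estimates of candidates that have modulus at least $3\kappa\nu/4$. Then $\supp z\subseteq S$ and $|z(n)-y(n)|\le\kappa\nu$ for all $|n|\le N$, as required.

\paragraph{The tree of hashings.}
For a large constant $C$, put
\[
\ell_0=\lceil\gamma\log_2(K/p)+2\log_2\log_2(NK/p)\rceil+C,\qquad \ell_i=2^i\ell_0 .
\]
Let $H\ge0$ be least with $\ell_H\ge4\log_2(20K/(\kappa^2p))$. Then $H=O(\log(1/\gamma))$ and $2^H=O(\log(K/p))$. Set $\zeta=1/(32BN(H+1))$. Since $\log(1/\zeta)=O(\log(NK/p))$, we can choose $C\ge128$ so that the bound of Lemma~\ref{lem:mix} is at most $2^{-\ell/2}$ for all $\ell\ge\ell_0$.

Take a complete binary tree of height $H$. Each node has a multiplier $\sigma\in\T$, and a node at height $i$ has an independent random prime $q\in[2^{\ell_i},2^{\ell_i+1}]$. A \emph{neighbor} of the node is a random point $\sigma+j/q+\xi$, distributed as in Lemma~\ref{lem:mix}. The multiplier of the root is uniform. The multipliers of the two children of a node are independent neighbors of that node.

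The \emph{target} $q^+$ of a node is the prime of its parent, or $2N+1$ at the root. A node at height $i$ takes the multiset $\cB$ of Lemma~\ref{lem:code} for the modulus $q^+$ and $L=C'\ell_i+\lceil\log_2q^+\rceil$, where $C'$ is a large integer constant. For each $\beta\in\cB$ it draws a fresh neighbor $\sigma'$ and a fresh uniform $a$. It then takes the \emph{pair} of measurements $(\sigma',a)$ and $(\sigma',a+\beta)$.

Each level $i<H$ uses $2^{H-i}\cdot O(\ell_i)=O(\ell_H)$ measurements, and $\ell_H=O(\log(K/p))$ if $H\ge1$. The root uses $O(\log(NK/p))$ measurements. This gives the stated number of samples.

\paragraph{Decoding.}
Each node receives a list of \emph{hints} $(\theta,r)\in\T\times\Z_q$. A leaf receives all hints with $\theta$ on the grid. A node processes a hint as follows.
\begin{enumerate}
\item For each $\beta\in\cB$, with neighbor $\sigma'=\sigma+j/q+\xi$, let $\theta'$ be the grid point nearest to $\theta+jr/q$. Let $\omega_\beta$ be $U_{\sigma',a+\beta}(\theta')/U_{\sigma',a}(\theta')$ scaled to modulus one, or $1$ if this is undefined.
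\item Decode $(\omega_\beta)$ into at most $101$ residues $r^+$ modulo $q^+$.
\item At the root, output each $r^+$ as a candidate in $[-N,N]$. At any other node, the multiplier has the form $\sigma=\sigma_{\rm parent}+j_0/q^++\xi_0$. Send the hints $(\theta-j_0r^+/q^+,\ r^+)$ to the parent.
\end{enumerate}
Every list has size $O(202^HB2^{\ell_0})$, which is $K(K/p)^\gamma\polylog(NK/p)$. Each hint takes polylogarithmic time. The time bound follows.

Fix $|n|\le N$. Call a node \emph{reliable} if all but a $10^{-3}$ fraction of its pairs consist of two measurements that are good for $n$. Call it \emph{successful} if it is reliable and either is a leaf or has a successful child. These events do not involve $h$ or $\nu$.

\begin{claim}
If the root is successful and $|y(n)|\ge\kappa\nu$, then $n$ is a candidate.
\end{claim}
\begin{proof}
There is a path of reliable nodes from a leaf to the root. We show by induction that its node at height $i$ receives a hint with $r\equiv n\pmod q$ and with $\theta$ within $1/(32B)+iN\zeta$ of $\sigma n$. This holds at the leaf.

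Given such a hint, each $\theta'$ is within $2/(32B)+(H+1)N\zeta\le1/(4B)$ of $\sigma'n$. For a good pair, \eqref{eq:good} has relative error at most $1/250$ in both measurements, and the factor $\Gamma(u)$ is the same in both. So $|\omega_\beta-e(\beta n)|\le1/20$. By Lemma~\ref{lem:code}, one of the decoded residues is $r^+\equiv n\pmod{q^+}$. In the corresponding hint for the parent, the error of $\theta$ has grown by at most $|\xi_0n|\le N\zeta$.
\end{proof}

\begin{claim}
The root is successful with probability at least $1-\frac122^{-\ell_H/4}$.
\end{claim}
\begin{proof}
Let $\phi(\sigma)=\Pr_a[(\sigma,a)\text{ is bad for }n]$. Its mean is at most $10^{-5}$. Condition on the values $\sigma,q,q^+$ of a node at height $i$. Its pairs are independent, and each contains a bad measurement with probability at most $2P_q\phi(\sigma)$. If $P_q\phi(\sigma)\le10^{-4}$, then by the Chernoff bound the node is unreliable with probability at most $2^{-\ell_i}$, provided $C'$ is large. The subtrees of its two children are conditionally independent.

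Define $\fail_{-1}=0$ and, with $q$ the random prime of height $i$,
\[
\fail_i(\sigma)=\min\Big\{1,\ \E_q\Big[\mathbf 1[P_q\phi(\sigma)>10^{-4}]+2^{-\ell_i}+\big(P_q\fail_{i-1}(\sigma)\big)^2\Big]\Big\}.
\]
By induction, for every value of $\sigma$ and $q^+$, a node at height $i$ is unsuccessful with conditional probability at most $\fail_i(\sigma)$.

Let $m_i$ be the mean of $\fail_i$ over uniform $\sigma$. Apply Lemma~\ref{lem:mix} and Chebyshev's inequality to $\phi$, and Lemma~\ref{lem:mix} to $\fail_{i-1}$. This gives
\[
m_i\le2\cdot10^8\,2^{-\ell_i/2}+2^{-\ell_i}+\big(m_{i-1}^2+2^{-\ell_i/2}\big)\le m_{i-1}^2+\tfrac142^{-\ell_i/4},
\]
where we used $\ell_i\ge128$. Since $\ell_i=2\ell_{i-1}$, induction yields $m_i\le\frac122^{-\ell_i/4}$.
\end{proof}

By the choice of $H$ and a union bound, with probability $1-p/2$ the root is successful for every $n\in S\cap[-N,N]$. This completes the proof of Lemma~\ref{lem:heavy}.\qed

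\medskip
The primes and the multisets $A_b$ are found by rejection sampling. Stopping after polylogarithmically many trials adds at most $p$ to the failure probability, and makes the time to draw the points a worst-case bound.

\subsection*{Correcting the state: proof of Lemma~\ref{lem:fit}}

Let $\kappa=1/(800C_0)$, and let $M$ be large in terms of $\kappa$. Fix a polynomial that approximates $\wh w$, together with its first derivative, to within $\kappa/M$ on $[-2M-1,2M+1]$. Let $\wt\Phi$ be defined like $\Phi$, with this polynomial in place of $\wh w$.

For $\lambda$ with separated support in $[s-M-1,s+M+1]$, put $\Delta_\lambda=\sum_{|s'-s|\le M}(\chi_{s'}\lambda-\alpha_{s'})$. Call $\lambda$ \emph{feasible} if
\begin{align}
\|\chi_{s'}\lambda-\alpha_{s'}\|&\le\nu\quad\text{for all }|s'-s|\le M,\label{eq:F1}\\
\sum_{|n-s|\le M}W(n-s)\,|\wt\Phi\Delta_\lambda(n)-z(n)|&\le13\kappa\nu.\label{eq:F2}
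\end{align}
Under~\eqref{eq:F1} we have $\|\Delta_\lambda\|\le3M\nu$, and hence
\begin{equation}\label{eq:poly}
|\wt\Phi\Delta_\lambda(n)-\Phi\Delta_\lambda(n)|\le3\kappa\nu\qquad\text{for }|n-s|\le M .
\end{equation}

\paragraph{The procedure.}
If no $\lambda$ is feasible, return $\alpha_s$. Otherwise, find an atom within $\nu/20$ of $\chi_s\lambda$ for some feasible $\lambda$. Return $0$ if its modulus is at most $\nu/10$, and return the atom otherwise. If all the data read are zero, use $\lambda=0$. In every case $\|\wt\alpha_s-\alpha_s\|\le2\nu$.

To implement this, note that $\lambda$ has $O(M)$ atoms and that each $\chi_{s'}$ is piecewise linear. Also $\|v\at f-v'\at{f'}\|$ is the maximum of $|v\varphi-v'\varphi'|$ over complex numbers with $|\varphi|,|\varphi'|\le1$ and $|\varphi-\varphi'|\le|f-f'|$. So the statement ``for some feasible $\lambda$, the atom $\chi_s\lambda$ has its mass and location in a given box'' is a fixed first-order formula in $O(1)$ real inputs. By Fact~\ref{fact:ts} it is decided in $O(1)$ operations. The mass is within $\nu$ of that of $\alpha_s$, and the location is in $[s-1,s+1]$. By Lemma~\ref{lem:dist}, bisection of this box reaches the required accuracy in $O(\log(2+\|\alpha_s\|/\nu))$ steps.

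\paragraph{The true spectrum is feasible.}
Assume (i) and (ii), and let $\lambda^*$ be the restriction of $\mu^*$ to $[s-M-1,s+M+1]$. It satisfies~\eqref{eq:F1} by (i). We have $h_\alpha-\Phi\Delta_{\lambda^*}=\sum_{|s'-s|>M}\Phi(\alpha^*_{s'}-\alpha_{s'})$. So by Lemma~\ref{lem:dist} and (i),
\[
\sum_nW(n-s)\,|h_\alpha(n)-\Phi\Delta_{\lambda^*}(n)|\lesssim\sum_{|u|>M}W(u)\,\nu\,(1+|u|/M)\lesssim\nu/M^2,
\]
with constants independent of $M$. For large $M$ this is at most $\kappa\nu$. With (ii) and~\eqref{eq:poly}, the left side of~\eqref{eq:F2} is at most $2(3+3)\kappa\nu+\kappa\nu=13\kappa\nu$.

\paragraph{Every feasible measure is accurate.}
Let $\lambda$ be feasible, and put $\psi=\sum_{|s'-s|\le M}\chi_{s'}$. Then $D:=\Delta_\lambda-\Delta_{\lambda^*}=\psi\lambda-\psi\lambda^*$. By~\eqref{eq:F2} and~\eqref{eq:poly},
\[
\sum_{|n-s|\le M}W(n-s)|\Phi D(n)|\le26\kappa\nu+12\kappa\nu .
\]
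By~\eqref{eq:F1} and Lemma~\ref{lem:dist}, $|\Phi D(n)|\lesssim\nu$ for all $n$, uniformly in $M$. So the terms with $|n-s|>M$ add at most $\kappa\nu$ when $M$ is large. Now apply Lemma~\ref{lem:stable} to $\psi\lambda$ and $\psi\lambda^*$. Since $\chi_s\psi=\chi_s$, it gives $\|\chi_s\lambda-\alpha_s^*\|\le39C_0\kappa\nu\le\nu/20$.

The atom found is therefore within $\nu/10$ of $\alpha^*_s$. If $\alpha_s^*=0$, it is replaced by $0$. In all cases the result is within $\nu/5$ of $\alpha^*_s$.\qed

\section{Proofs for combining multiple stages}

\begin{algorithm}[ht]
\caption{Continuous sparse Fourier transform, for $T=1$}\label{alg:main}
\begin{algorithmic}[1]
\State Take $\kappa,M$ from Lemma~\ref{lem:fit}. Set $N=\lceil F\rceil+M$ and $K=\Theta(k)$.
\State Sample $x$ at the points of Lemma~\ref{lem:heavy}, viewed in $[0,1)$.
\State Sample $x$ at $m=O(k\log(1/p))$ uniform points. Let $\nu_0$ be $4$ times the largest modulus seen.
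\State $\alpha\gets0$. If $\nu_0=0$, return $k$ zero tones.
\For{$\nu=\nu_0,\ \nu_0/2,\ \dots,\ \nu_0/2^R$, where $R=O(\log(k/(p\delta)))$}
\State $z\gets\mathsf{Heavy}$ applied to $\nu$ and $Y=w\cdot(x-x_{\mu_\alpha})$.
\State Call $s$ \emph{active} if $|s|\le\lceil F\rceil$ and $\alpha$ or $z$ is nonzero within distance $M$ of $s$.
\State If more than $C_1k$ positions are active, leave the loop.
\State For all active $s$ simultaneously, $\alpha_s\gets\mathsf{LocalFit}(s,\nu,\alpha,z)$.
\EndFor
\State \Return $\mathsf{Extract}(\alpha)$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:stages}]
If $\N=0$, then almost surely all samples vanish and the output is exact. So assume $\N>0$, and put $\nu_*=\N/\sqrt k$. At an inactive position $\mathsf{LocalFit}$ would return $0=\alpha_s$. We may therefore analyze a stage as if it updated every $|s|\le\lceil F\rceil$.

\emph{The initial scale.} We claim that $\nu_0\ge\|v\|_2$ with probability $1-p$. This is trivial if $v=0$, so suppose $\|g\|_2\le\|v\|_2/5$. We have $|x^*|\le\sqrt k\|v\|_2$ everywhere. Let $\wt x$ be the pointwise projection of $x$ onto the disc of this radius. Then $|\wt x-x^*|\le|g|$. By Fact~\ref{fact:mv}, $\|\wt x\|_2\ge(2^{-1/2}-1/5)\|v\|_2\ge\|v\|_2/2$. Hence $|x|\ge\|v\|_2/4$ on a set of measure at least $3/(16k)$, and the claim follows.

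By Markov's inequality, also $\nu_0\le4(\sqrt k\|v\|_2+\sqrt{m/p}\,\|g\|_2)$ with probability $1-p$. Then $\nu_0/\nu_*\le\poly(k/(p\delta))$, so the last scale $\nu_0/2^R$ is below $\nu_*$. We assume both events from now on.

\emph{The local noise level.} Let $G=wg$, and define
\[
\cE(s)=\sup_{n\in\Z}\frac{|\wh G(n)|}{1+|s-n|/M}.
\]
Bounding the squared supremum by a sum, and using the triangle inequality, we get
\begin{equation}\label{eq:E}
\sum_s\cE(s)^2\lesssim\N^2,\qquad\cE(s')\le\cE(s)\,(1+|s-s'|/M).
\end{equation}
We will show that the following holds at the start of every stage, up to and including the first one with $\nu<\nu_*$.
\begin{enumerate}
\item[(a)] If $\cE(s)\le2\kappa\nu$, then $\err(s)\le\nu\cdot\mathbf 1[\alpha_s^*\ne0]$.
\item[(b)] If $\cE(s)>2\kappa\nu$, then $\err(s)\le5\cE(s)/\kappa$.
\end{enumerate}

\emph{A fixed dominating vector.} Let $\Sigma$ be the set of $s$ with $\alpha^*_s\ne0$ or $\cE(s)>2\kappa\nu_*$. By~\eqref{eq:E}, $|\Sigma|\lesssim k$. Put
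\[
\bar\rho(s)=\mathbf 1[s\in\Sigma]\cdot\max\{1,\,5\cE(s)/(\kappa\nu_*)\}.
\]
By Cauchy--Schwarz and~\eqref{eq:E}, $\|\bar\rho\|_1\lesssim k$. For $\nu\ge\nu_*$, (a) and (b) imply $\err\le\nu\bar\rho$. By Lemma~\ref{lem:dist} they therefore imply $|h_\alpha|\le\nu\rho$, where $\rho$ is a suitable constant times $W*\bar\rho$.

The vector $\rho$ depends only on the input. For a suitable $K=\Theta(k)$ we have $\|\rho\|_1\le K$ and $\|G\|_2^2\le K\nu_*^2$. Assume the event of Lemma~\ref{lem:heavy} for $(\rho,G,\nu_*)$. The function given to $\mathsf{Heavy}$ is $Y=\sum_nh_\alpha(n)e(n\,\cdot)+G$, so the lemma applies in every stage with $\nu\ge\nu_*$ in which (a) and (b) hold.

\emph{Induction.} Initially $\err(s)\le\nu_0\mathbf 1[\alpha_s^*\ne0]$ for all $s$, which gives (a) and (b). Suppose they hold at a scale $\nu\ge\nu_*$. Then $z$ has $O(k)$ nonzero entries and $\alpha$ is supported in $\Sigma$. For a large constant $C_1$, the algorithm does not leave the loop.

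To prove (a) at scale $\nu/2$, take $|s|\le\lceil F\rceil$ with $\cE(s)\le\kappa\nu$. By~\eqref{eq:E}, $\cE(s')\le\kappa\nu(1+|s-s'|/M)$. Together with (a) and (b), this gives hypothesis (i) of Lemma~\ref{lem:fit}. For $|n-s|\le M$ we have
\[
|z(n)-h_\alpha(n)|\le\kappa\nu+|\wh G(n)|\le\kappa\nu+2\cE(s)\le3\kappa\nu,
\]
which is (ii). The conclusion of that lemma is (a) at scale $\nu/2$. Positions with $|s|>\lceil F\rceil$ always have error zero.

To prove (b), take $s$ with $\cE(s)>\kappa\nu$. Let $\nu'\ge\nu$ be the last scale at which case (a) applied to $s$, or $\nu_0$ if there is none. Then $\nu'\le\cE(s)/\kappa$, and $\err(s)\le\nu'$ held at the start of that stage. The changes to $\alpha_s$ since then total at most $2(\nu'+\nu'/2+\cdots)=4\nu'$. So $\err(s)\le5\cE(s)/\kappa$.

\emph{The remaining stages.} At the start of the first stage with $\nu<\nu_*$, (a), (b) and~\eqref{eq:E} give $\sum_s\err(s)^2\lesssim k\nu_*^2+\N^2\lesssim\N^2$. From then on, whatever $\mathsf{Heavy}$ returns, a stage moves at most $C_1k$ atoms, each by at most $2\nu$. So $(\sum_s\err(s)^2)^{1/2}$ grows by at most $4\nu_*\sqrt{C_1k}\lesssim\N$ in total.

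\emph{Cost.} Since $k\le N\lesssim F$, the number of samples is as claimed. The state always has at most $C_1k$ nonzero atoms, each of modulus at most $4\nu_0$. Thus the calls to $\mathsf{LocalFit}$ take time $O(kR)$ per stage.

It remains to evaluate $x_{\mu_\alpha}$ at the points $t_j=(a+j\sigma)\bmod1$ of a measurement, to within $\kappa\nu/1000$. For an atom $\alpha_s$ located at $f$, write $e(ft_j)=e(sa)\,e(js\sigma)\,e((f-s)t_j)$. Expand the last factor in a Taylor series with $O(R)$ terms. For each power of $t_j$, the sum over $s$ is computed by Fact~\ref{fact:nufft}. This takes time $k\polylog(k/(p\delta))$ per measurement, and the time bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
For each nonzero $\alpha_s=u\at f$ with $|f-s|\le2/3$, form the \emph{candidate} $\tau_s=(u/\chi_s(f))\at f$. Scan the candidates in order of decreasing modulus. Keep a candidate if no previously kept one is within distance $1$ of it. Output the $k$ largest kept candidates, padded with zero tones if necessary.

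Say that $\tau_s$ \emph{represents} tone $i$ if its location is within $1/10$ of $f_i$ and $\|\tau_s-v_i\at{f_i}\|\le C\err(s)$, where $C\ge60$ is a large constant. Suppose that $\alpha_s$ or $\alpha_s^*$ has modulus above $20\err(s)$. By Lemma~\ref{lem:dist}, both are then nonzero and their locations differ by at most $1/20$. On $[s-3/4,s+3/4]$ the function $1/\chi_s$ is bounded and Lipschitz. This gives two facts.
\begin{itemize}
\item Each candidate $\tau_s$ either represents a tone or has modulus at most $C\err(s)$.
\item If $s$ is the integer nearest to $f_i$ and $|v_i|>40\err(s)$, then $\tau_s$ exists and represents tone $i$.
\end{itemize}

Let $\bar e_i=\max_{|s-f_i|\le3}\err(s)$ and $\mathcal R=\sum_s\err(s)^2$. By separation, $\sum_i\bar e_i^2\lesssim\mathcal R$. Call tone $i$ \emph{large} if $|v_i|>3C\bar e_i$. The other tones have total squared modulus $O(\mathcal R)$.

A large tone has a representative, and all its representatives have modulus above $2|v_i|/3$. Any other candidate within $1.1$ of $f_i$ represents no tone, by separation, and so has modulus below $|v_i|/3$. Hence the first representative in the scan is kept. No tone has two kept representatives, since they would be within $1/5$ of each other.

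Call a kept candidate \emph{extra} if it does not represent a large tone. An extra candidate $\tau_s$ has modulus at most $C\err(s)$, or represents a tone $i$ that is not large and has modulus at most $4C\bar e_i$. So the extra candidates have total squared modulus $O(\mathcal R)$.

Suppose the representatives of $j\ge1$ large tones are not among the $k$ largest kept candidates. Then the output contains at least $j$ extra candidates, each at least as large as these representatives. So those $j$ tones also have total squared modulus $O(\mathcal R)$.

Match every other large tone with its representative, at cost at most $C^2\bar e_i^2$. Match the remaining tones and outputs arbitrarily, using $\|\tau-\tau'\|\le\|\tau\|+\|\tau'\|$. The total cost is $O(\mathcal R)$.
\end{proof}

\section{Proof for converting~\eqref{eq:2} into~\eqref{eq:3}}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Let $d_i=\|v_i'\at{f_i'}-v_i\at{f_i}\|$ and $\Delta_i=f_i'-f_i$. If $|\Delta_i|>1$, then $|v_i|+|v_i'|\le2d_i$. Apply Fact~\ref{fact:mv} separately to the true and the recovered tones with these indices. Their contribution to $\|x'-x^*\|_2$ is $O(\|d\|_2)$. The other indices contribute
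\[
\sum_i(v_i'-v_i)e(f_it)+\sum_{l\ge1}\frac{(2\pi\mathbf it)^l}{l!}\sum_iv_i'\Delta_i^l\,e(f_it).
\]
Here $|v_i'-v_i|\le d_i$ and $|v_i'\Delta_i^l|\le d_i$. By Fact~\ref{fact:mv}, each sum over $i$ has norm $O(\|d\|_2)$, and $\sum_l(2\pi)^l/l!$ converges.
\end{proof}

\section{Lower Bounds}

We again take $T=1$.

\begin{proof}[Proof of Theorem~\ref{thm:lbsamples}]
Let $\mathrm{dist}$ be the square root of the left side of~\eqref{eq:2}, minimized over indexings, or else the $L^2$ distance, according to which guarantee is assumed. Both satisfy the triangle inequality. Success implies $\mathrm{dist}(x',x^*)\le(A+1)\N$.

Put $b=1/(60(A+1))$ and $\delta_0=b^2$. Call an input \emph{valid} if $\|v\|_2^2=k$ and $\|g\|_2^2\le31b^2k$. On a valid input, success implies $\mathrm{dist}(x',x^*)\le\sqrt k/10$. Let $D=\lfloor F/(2k)\rfloor$, so that $D\ge\max(4,\eta)$.

\emph{The term $k\log(F/k)$.} We let the noise quantize the signal. Let
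\[
x^*(t)=\sum_{i=0}^{k-1}\varsigma_i\,e\big((2Di+u_i)t\big),
\]
with independent uniform $\varsigma_i\in\{\pm1\}$ and $u_i\in\{0,\dots,D-1\}$. Where $|x^*(t)|\le\sqrt k/b$, let $x(t)$ be the nearest point of $b\sqrt k(\Z+\mathbf i\Z)$. Elsewhere let $x(t)=0$. Then $x$ takes values in a fixed set of size $V=O(b^{-4})$, and
\[
\|g\|_2^2\le b^2k+\frac{b^2}k\int_0^1|x^*|^4\dd t .
\]
Since $\E|x^*(t)|^4\le3k^2$, the input is valid with probability at least $0.9$. So for some fixing of the algorithm's random choices, the output is within $\sqrt k/10$ of $x^*$ for at least $0.8\,(2D)^k$ of the signals. With these choices fixed, there are at most $V^m$ possible outputs.

Integer frequencies are orthonormal. Hence two signals that differ at $j$ indices are at distance at least $\sqrt{2j}$, in either sense. Two signals served by the same output therefore differ in at most $k/50$ indices. So one output serves at most $2^k(2D)^{k/50}$ signals. Using $2D\ge8$, we get $V^m\ge(2D)^{k/2}$, and thus $m\gtrsim k\log(F/k)$.

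\emph{The term $k\log(1/p)$.} We let the noise hide a signal that is concentrated in time. Let
\[
x^*(t)=\pm\sum_{j=0}^{k-1}e\big(jD(t-t_0)\big),
\]
with a uniform sign and uniform $t_0\in[0,1]$. Let the \emph{core} be the set of $t$ for which $D(t-t_0)$ is within $1/(b^2k)$ of an integer. At distance $u$ from an integer we have $|x^*|\le1/(2u)$. So the energy of $x^*$ outside the core is at most $b^2k/2$.

Split $[0,1]$ into $n_0$ equal cells, and erase each cell independently with probability $b^2$. Let $x=x^*$ on the unerased part of the core, and $x=0$ elsewhere. The energy of $x^*$ on the erased cells has mean $b^2k$ and variance at most $k^4/n_0$. So the input is valid with probability $1-o(1)$ as $n_0\to\infty$.

Fix the algorithm's random choices, and consider the at most $m$ points that it queries when all answers are zero. Let $X$ be the number of them in the core, so that $\E_{t_0}X\le2m/(b^2k)$. By Jensen's inequality, all answers are indeed zero with probability at least
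\[
\E\,b^{2X}\ge b^{4m/(b^2k)} .
\]
In that case the output does not depend on the sign. Since $\mathrm{dist}(x^*,-x^*)\ge\sqrt{2k}$, on a valid input the output fails for at least one of the two signs. Letting $n_0\to\infty$ gives $p\ge\frac12b^{4m/(b^2k)}$. Hence $m\gtrsim k\log(1/p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lbduration}]
Here $\eta=2-\eps$. As in~\cite{M15}, we split a trigonometric polynomial that is small on the observed interval into its even and odd terms. Let
\[
P(t)=\Big(\frac{1+e(\eta t/2+\eps/4)}2\Big)^{2k-1}.
\]
For $t\in[0,1]$ the argument $\eta t/2+\eps/4$ lies in $[\eps/4,1-\eps/4]$. Therefore $|P(t)|\le\cos(\pi\eps/4)^{2k-1}\le\exp(-c\eps^2k)$.

The frequencies of $P$ are $j\eta/2$ for $0\le j<2k$. Write $P=x_0-x_1$, where $x_0$ collects the even $j$ and $-x_1$ the odd $j$. Each of $x_0,x_1$ has $k$ tones with gap $\eta$. By the symmetry of the binomial coefficients, their amplitude vectors have the same $\ell_2$ norm $\beta$. Their $\ell_1$ norms are $1/2$, so $\beta\ge1/(2\sqrt k)$.

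The observation $x=x_0$ arises both from $(x^*,g)=(x_0,0)$ and from $(x^*,g)=(x_1,P)$. With positive probability, one output is correct for both. Every frequency of $x_0$ is at least $1/2$ away from every frequency of $x_1$. By Lemma~\ref{lem:dist} and the triangle inequality,
\[
\beta\lesssim A\big(\sqrt\delta\,\beta+\exp(-c\eps^2k)\big),
\]
with an absolute implied constant. This gives the stated bound on $A$.
\end{proof}

\end{document}
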